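# Extended moduli spaces and spectral gap for the mapping class group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, let $\Gamma$ be its mapping class group, let $G$ be a compact connected semisimple Lie group, and let $X$ be a connected component of $\operatorname{Hom}(\pi_1\Sigma,G)/G$, endowed with its symplectic volume. We show that (i) $\Gamma$ acts on $X$ with spectral gap when every simple factor of $G$ has dimension at most $\max(g,3)$, in particular for $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ in every genus and for $\mathrm{SU}(n)$ when $g\ge n^2-1$; (ii) the action is strongly ergodic for every $G$ when $g\ge3$; (iii) for $G=\mathrm{SU}(2)$, every infinite normal subgroup of $\Gamma$, for example every term of the Johnson filtration, acts ergodically and indeed strongly ergodically.

## Introduction

This paper treats a problem in ergodic theory. Let $\Sigma$, $\Gamma$, $G$, and $X$ be as above, and let $m$ be the symplectic volume of $X$, scaled to total mass one. By theorems of Goldman [14] and Pickrell and Xia [24], $\Gamma$ acts ergodically on $(X,m)$. The action has a *spectral gap* when there are a finite set $S\subset\Gamma$ and $\varepsilon>0$ such that
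$$\max_{\varphi\in S}\|f\circ\varphi-f\|_2\ge\varepsilon\|f\|_2$$
for every $f\in L^2(X,m)$ of mean zero. It is *strongly ergodic* when every sequence of measurable sets $B_k$ with $m(\varphi B_k\triangle B_k)\to0$ for all $\varphi$ satisfies $m(B_k)(1-m(B_k))\to0$. A spectral gap implies strong ergodicity, which implies ergodicity.

Goldman [15] posed the problem of understanding the unitary representation of $\Gamma$ on $L^2(X)$. A first question is whether the constants are isolated in it. Property (T) would say that they are, but property (T) fails in genus 2, and we know no proof of it in any genus. To our knowledge neither a spectral gap nor strong ergodicity has been established for a closed surface and a non-abelian $G$.

We obtain three results. Firstly, there is a spectral gap whenever the simple factors of $G$ have dimension at most $\max(g,3)$; see Theorem 5.1. Hence $m$ is the only invariant mean on $L^\infty(X)$, and random walks on $\Gamma$ mix exponentially fast. Secondly, for $g\ge3$ the action is strongly ergodic with no restriction on $G$; see Theorem 5.3. Thirdly, for $G=\mathrm{SU}(2)$, every infinite normal subgroup is strongly ergodic; see Theorem 6.1. Here ergodicity was known for the Johnson kernel [10] and the Torelli group [2]. For general normal subgroups, Marché and Wolff [22] proved the weaker statement that almost every orbit is dense. We do *not* settle the spectral gap for large groups in small genus; Section 7 describes the difficulty.

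The symplectic 2-form can be written, as in [17], by pairing a universal form on the nerve of $G$ with a chain in a *free* group. The result lives on a smooth compact manifold, a product of copies of $G$. It is natural in the free group, and it makes sense at the singular points of $X$ as well as at the regular ones. A sequence of almost invariant functions either oscillates on the regular part of $X$ or concentrates along a singular stratum. In the first case, the 2-form turns the directions of oscillation into twisted cohomology classes. In the second case, the smooth model turns the directions of approach into such classes. Either way we obtain a $\Gamma$-invariant measure on a space of rays in twisted cohomology. The same 2-form polarizes a Hodge structure on this cohomology, and the average of the logarithm of the Hodge norm is a plurisubharmonic function on the moduli space of curves. This function must be constant, and that leads to a contradiction.

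We add some comments on the origin of these techniques. The symplectic structure is due to Atiyah and Bott [1] and Goldman [13]. Its finite dimensional construction goes back to Karshon [20] and Weinstein [33] and was developed by Huebschmann [17] and Jeffrey [19]. For linear actions on tori, the link between spectral gaps and invariant measures on projective space is classical, cf. [11]. DeWitt and Dolgopyat [6] used microlocal analysis to derive essential spectral gaps for random diffeomorphisms of closed manifolds from an expansion hypothesis on the cotangent bundle. Expansion of this kind has been studied for the one-holed torus by Chung [5]. The variation formula for the Hodge norm is Forni's [9] in the untwisted case; see also Toledo [32]. The use of Clifford's inequality in Section 4 is due to Landesman and Litt [21], who treated finite orbits. Theorem 3.6 extends their mechanism from finite orbits to arbitrary invariant measures.

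Standard facts about mapping class groups and Teichmüller space may be found in [7].

## 1. The 2-form

Let $F$ be the free group on $a_1,b_1,\dots,a_g,b_g$, let $r=\prod[a_j,b_j]$, and let $\pi=F/\langle\!\langle r\rangle\!\rangle=\pi_1\Sigma$. The group $A$ of automorphisms of $F$ fixing $r$ maps onto $\Gamma$. Fix an invariant inner product on the Lie algebra $\mathfrak g$ of $G$, and write
$$M=\operatorname{Hom}(F,G)=G^{2g},\qquad R=\operatorname{Hom}(\pi,G)\subset M .$$
The group $A$ acts smoothly on $M$ by $\varphi\rho=\rho\circ\varphi^{-1}$. This action preserves $R$ and commutes with conjugation by $G$.

For $\rho\in M$, let $\mathfrak g_\rho$ be $\mathfrak g$ with the $F$-action $\operatorname{Ad}\circ\rho$. The rule $u(x)=\dot\rho(x)\rho(x)^{-1}$ identifies $T_\rho M$ with the space $Z^1(F;\mathfrak g_\rho)$ of cocycles. The coboundaries are the vectors tangent to the $G$-orbit, and the derivative of $\varphi$ is $u\mapsto u\circ\varphi^{-1}$. For $\rho\in R$, the cocycles of $\pi$ are those with $u(r)=0$.

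Choose a 2-chain $c=\sum n_i[x_i|y_i]$ in the normalized bar complex of $F$ with boundary $\pm[r]$, the sign being such that $c$ passes to a fundamental cycle of $\pi$. Pairing Shulman's 2-form on $G\times G$ with $c$, as in Sections 2 and 6 of [17], gives the 2-form
$$\omega_\rho(u,u')=\tfrac12\sum_i n_i\Big(\langle u(x_i),x_iu'(y_i)\rangle-\langle u'(x_i),x_iu(y_i)\rangle\Big)\tag{1.1}$$
on $M$. Let $X$ be a component of $R/G$, and let $X^\circ\subset X$ be the open dense set of classes whose stabilizer is the centre of $G$. This is a smooth manifold with $T_{[\rho]}X^\circ=H^1(\pi;\mathfrak g_\rho)$.

**Proposition 1.2.** *At every $\rho\in R$, the form (1.1) induces on $H^1(\pi;\mathfrak g_\rho)$ the non-degenerate pairing which is given on de Rham representatives by $\int_\Sigma\langle\eta\wedge\eta'\rangle$. These pairings are preserved by $A$ and $G$. On $X^\circ$ they constitute a $\Gamma$-invariant symplectic structure of finite volume.*

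*Proof.* On cocycles of $\pi$, formula (1.1) is the cup product evaluated on the fundamental cycle, and Poincaré duality applies. For $\varphi\in A$, the chain $\varphi_*c-c$ is a cycle of $F$ and hence a boundary. Naturality of the pairing therefore gives invariance.

By Section 6 of [17], adding an integral of the Cartan 3-form makes $\omega$ an equivariantly closed form near $R$. Its reduced space is the compact space $R/G$. The strata of a compact reduced space are symplectic and have finite volume [30]. $\square$

We regard the normalized volume $m$ of $X^\circ$ as a measure on $X$. We shall use the following theorem.

**Theorem 1.3** (Goldman [14], Pickrell and Xia [24]). *For every compact connected $G$, the group $\Gamma$ acts ergodically on each component of $R/G$.*

## 2. Almost invariant functions

Let $N$ be a subgroup of $\Gamma$. An *$N$-sequence* is a sequence of unit vectors $f_k\in L^2(X,m)$ which converges weakly to zero and satisfies $\|f_k\circ\varphi-f_k\|_2\to0$ for every $\varphi\in N$. After passing to a subsequence, we always assume that the measures $\sigma_k=|f_k|^2m$ converge weakly to a probability measure $\sigma$ on the compact space $X$. In total variation,
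$$\|\varphi_*\sigma_k-\sigma_k\|\to0,\qquad\varphi\in N.\tag{2.1}$$
Write $SX^\circ$ for the bundle of rays in $TX^\circ$.

**Lemma 2.2.** *For every $N$-sequence, there is an $N$-invariant measure on $SX^\circ$ which projects to the restriction of $\sigma$ to $X^\circ$.*

*Proof.* We use the microlocal defect measure of Gérard [12] and Tartar [31]. Since $f_k$ tends weakly to zero, there are a subsequence and a positive Radon measure $\nu$ on the bundle of rays in $T^*X^\circ$ such that
$$\langle Pf_k,f_k\rangle\to\int p\,d\nu$$
for every classical pseudodifferential operator $P$ of order zero with compactly supported kernel. Here $p$ is the principal symbol of $P$. Taking multiplication operators for $P$, we see that $\nu$ projects to $\sigma|_{X^\circ}$.

Let $U$ be the unitary operator induced by $\varphi\in N$. Then $U^{-1}PU$ is an operator of the same kind, and its principal symbol is $p$ transported by the cotangent lift of $\varphi$. Since $\|Uf_k-f_k\|_2\to0$, both operators give the same limit. Thus $\nu$ is invariant. Finally, by (1.2), the form $\omega$ identifies $T^*X^\circ$ with $TX^\circ$ equivariantly. $\square$

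To treat regular and singular points together, we make the following definition. An *invariant family* consists of a standard Borel $A$-space $Y$, an invariant probability measure $\nu$ on $Y$, and a Borel map $y\mapsto(\rho_y,u_y)$, subject to two conditions:

1. $\rho_y\in R$, and $u_y$ is a cocycle representing a non-zero class in $H^1(\pi;\mathfrak g_{\rho_y})$.
2. For $\varphi\in A$, the pair $(\rho_{\varphi y},[u_{\varphi y}])$ arises from $(\rho_y\circ\varphi^{-1},[u_y\circ\varphi^{-1}])$ by conjugation with an element of $G$ and multiplication of the class by a positive number.

A $\Gamma$-invariant probability measure on $SX^\circ$ gives an invariant family, by a Borel choice of representatives.

**Lemma 2.3.** *If a $\Gamma$-sequence has $\sigma(X\setminus X^\circ)>0$, then there is an invariant family.*

*Proof.* Lift $\sigma_k$ and $\sigma$ to $G$-invariant measures on $R\subset M$, keeping the notation. The lifts still converge and satisfy (2.1) for $\varphi\in A$. The compact $G$-manifold $M$ has finitely many orbit types. Hence $\sigma(Z)>0$ for the set $Z\subset M$ of points of some orbit type other than that of the centre. This set is a locally closed $A$-invariant submanifold. It is closed in the invariant open set $U=M\setminus(\overline Z\setminus Z)$, and the measures $\sigma_k$ are carried by $U\setminus Z$.

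Let $\widetilde U$ be the real oriented blow-up of $U$ along $Z$, in which $Z$ is replaced by the bundle $SZ$ of normal rays. The projection $\widetilde U\to U$ is proper. The action of $A$ extends to an action on $\widetilde U$ by homeomorphisms, given on $SZ$ by the derivative. Let $\widetilde\sigma$ be a vague limit point of the $\sigma_k$ on $\widetilde U$. It is invariant by (2.1), and by properness it projects to $\sigma|_U$. Its restriction to $SZ$ is thus a non-zero finite invariant measure, carried by the closure of $R\cap(U\setminus Z)$.

We identify the normal rays. Let $\rho\in Z$ have stabilizer $H$, and write $\mathfrak g=\mathfrak g^H\oplus\mathfrak m$, an orthogonal sum. Both summands are $F$-submodules, since $\rho(F)$ commutes with $H$. By the slice theorem,
$$T_\rho Z=B^1(F;\mathfrak g_\rho)+Z^1(F;\mathfrak g^H),\qquad T_\rho M/T_\rho Z=H^1(F;\mathfrak m).\tag{2.4}$$
Give $M$ the bi-invariant product metric, and represent a normal ray by a unit vector $u\perp T_\rho Z$. Then $u$ takes values in $\mathfrak m$ and is not a coboundary. By (2.4), the action of $A$ on the pairs $(\rho,u)$ satisfies condition 2.

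It remains to show that $\rho(r)=1$ and $u(r)=0$ whenever $(\rho,u)$ is a limit of points $\rho_j\in R\setminus Z$. The first assertion holds because $R$ is closed. For the second, use a tubular neighbourhood to write $\rho_j=\exp(t_ju_j)\rho_j'$ on the generators. Here $\rho_j'\in Z$, the vector $u_j$ is a unit normal at $\rho'_j$, and $t_j\to0$, $(\rho_j',u_j)\to(\rho,u)$. Since $\rho_j(r)=1$,
$$\rho_j'(r)=\exp\big(-t_ju_j(r)+O(t_j^2)\big).$$
The left-hand side is close to $1$ and is fixed by the stabilizer $H_j$ of $\rho'_j$. Its logarithm therefore lies in $\mathfrak g^{H_j}$. But $u_j(r)$ is orthogonal to $\mathfrak g^{H_j}$. Hence $u_j(r)=O(t_j)$, and $u(r)=0$.

The normalized restriction of $\widetilde\sigma$ to the invariant set $\{(\rho,u)\in SZ:\rho(r)=1,\ u(r)=0\}$ is the required family. $\square$

**Proposition 2.5.** *Every $\Gamma$-sequence gives rise to an invariant family. If the $f_k$ are uniformly bounded functions, the family can be chosen so that the distribution of $[\rho_y]$ is absolutely continuous with respect to $m$.*

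*Proof.* Apply (2.2) when $\sigma(X^\circ)=1$, and (2.3) otherwise. If $|f_k|^2\le C$, then $\sigma\le Cm$, so the first case occurs. $\square$

## 3. The Hodge norm

Let $\mathcal T$ be the Teichmüller space of $\Sigma$. Fix $\rho\in R$ and a non-zero class $v=[u]\in H^1(\pi;\mathfrak g_\rho)$. For $J\in\mathcal T$, let $e_v(J)>0$ be the minimum of $\int_\Sigma|\eta|^2$ over the closed $\mathfrak g_\rho$-valued 1-forms $\eta$ representing $v$. A $k$-quasiconformal map distorts this integral by a factor of at most $k$. Hence, with $d_{\mathcal T}$ the Teichmüller distance,
$$|\log e_v(J)-\log e_v(J')|\le 2d_{\mathcal T}(J,J').\tag{3.1}$$

For fixed $J$, the number $e_v(J)$ is a Borel function of $(\rho,u)$. Indeed, choose a compactly supported smooth function $\chi$ on the universal cover $\widetilde\Sigma$ whose translates sum to one. The primitives of the forms representing $v$ are, up to constants, the maps
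$$z\longmapsto\sum_{x\in\pi}\chi(x^{-1}z)\big(x\cdot\psi(x^{-1}z)+u(x)\big),\qquad \psi\in C^\infty(\widetilde\Sigma,\mathfrak g).$$
For fixed $\psi$ the energy is continuous in $(\rho,u)$, so the infimum is upper semicontinuous.

For $J\in\mathcal T$, let $K$ be the canonical bundle, and let $\mathcal V$ be the holomorphic bundle defined by $\mathfrak g_\rho\otimes\mathbf C$. It carries a non-degenerate complex bilinear form $\langle\cdot,\cdot\rangle$. We use the following standard facts, cf. [34] and [21]. The spaces
$$H^{1,0}_J=H^0(K\otimes\mathcal V)\subset H^1(\pi;\mathfrak g_\rho)\otimes\mathbf C$$
form a variation of Hodge structure of weight one over $\mathcal T$, polarized by $\omega$. Thus they are Lagrangian, they depend holomorphically on $J$, and $h(\alpha,\beta)=i\omega(\alpha,\bar\beta)$ is positive definite on them. If $v=\alpha+\bar\alpha$ with $\alpha\in H^{1,0}_J$, then $e_v(J)=2h(\alpha,\alpha)$.

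Along a holomorphic disc $t\mapsto J_t$, the space $H^{1,0}_{J_t}$ is the graph of a holomorphic family of linear maps $B_t\colon H^{1,0}_{J_0}\to H^{0,1}_{J_0}$ with $B_0=0$. The derivative $B'$ at $t=0$ is the cup product with the Kodaira-Spencer class $\kappa$ of the disc. Up to a non-zero constant,
$$\omega(B'\alpha,\beta)=\int_\Sigma\kappa\,\langle\alpha,\beta\rangle,\qquad\alpha,\beta\in H^{1,0}_{J_0},\tag{3.2}$$
where $\langle\alpha,\beta\rangle$ is a holomorphic quadratic differential.

Call $v$ *rigid* when $\log e_v$ is pluriharmonic on $\mathcal T$.

**Lemma 3.3.** *The function $\log e_v$ is plurisubharmonic. If $v$ is rigid, then $e_v$ is constant and, for every $J$, the $(1,0)$-part $\alpha$ of $v$ satisfies*
$$\langle\alpha,\beta\rangle=0\quad\text{for all }\beta\in H^0(K\otimes\mathcal V).\tag{3.4}$$

*Proof.* Consider a disc as above, and write $v=\alpha+\bar\alpha$ at $J_0$, scaled so that $h(\alpha,\alpha)=1$. Put $C_t\beta=\overline{B_t\beta}$. Since the graph of $B_t$ is Lagrangian, $C_t$ is self-adjoint for $\operatorname{Re}h$. The $(1,0)$-part of $v$ at $J_t$ is $\beta+B_t\beta$, where $(1+C_t)\beta=\alpha$. Hence
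$$\tfrac12e_v(J_t)=|\beta|^2-|C_t\beta|^2=\operatorname{Re}h\big((1-C_t)(1+C_t)^{-1}\alpha,\alpha\big).$$
Expanding, we obtain
$$\tfrac12e_v(J_t)=1-2\operatorname{Re}\big(i\omega(\alpha,B_t\alpha)\big)+2|C_t\alpha|^2+O(|t|^3).$$
The function $i\omega(\alpha,B_t\alpha)$ is holomorphic in $t$. Its derivative $b$ at zero satisfies $|b|\le|B'\alpha|$. Therefore, at $t=0$,
$$\partial_t\partial_{\bar t}\log e_v(J_t)=2|B'\alpha|^2-|b|^2\ \ge\ |B'\alpha|^2.\tag{3.5}$$
This proves plurisubharmonicity.

If $v$ is rigid, then $B'\alpha=0$ for every disc. In particular $b=0$, so $de_v=0$. Moreover, by (3.2), the quadratic differential $\langle\alpha,\beta\rangle$ pairs to zero with every $\kappa\in H^1(K^{-1})$. It vanishes by Serre duality. $\square$

**Theorem 3.6.** *In an invariant family, the class $[u_y]$ is rigid for almost every $y$.*

*Proof.* Write $e_y$ for the function associated with $[u_y]$, fix $J_0\in\mathcal T$, and put
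$$\Psi(J)=\int_Y\log\frac{e_y(J)}{e_y(J_0)}\,d\nu(y).$$
By (3.1) the integrand is bounded, and $\Psi$ is Lipschitz. By (3.3), $\Psi$ is plurisubharmonic.

Condition 2 shows that $e_{\varphi y}(\varphi J)/e_y(J)$ does not depend on $J$. Together with the invariance of $\nu$, this gives
$$\Psi(\varphi J)=\Psi(J)+\Psi(\varphi J_0).$$
Thus $\varphi\mapsto\Psi(\varphi J_0)$ is a homomorphism from $\Gamma$ to $\mathbf R$. It vanishes because $\Gamma$ has finite abelianization. So $\Psi$ descends to the moduli space of curves with level 3 structure, a smooth irreducible quasi-projective variety.

Any two points of this variety lie on an irreducible algebraic curve. Let $C$ be the normalization of that curve, a Riemann surface of finite type. Its universal cover maps holomorphically and non-trivially to the bounded domain $\mathcal T$, so $C$ is hyperbolic. By Royden's theorem [28], the Teichmüller metric is the Kobayashi metric. Hence $\Psi$ induces a subharmonic function on $C$ which is Lipschitz for the hyperbolic metric.

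In a coordinate $z$ at a puncture of $C$, we therefore have $\Psi=O(\log\log(1/|z|))$. For every $\varepsilon>0$, the subharmonic function $\Psi+\varepsilon\log|z|$ tends to $-\infty$ at the puncture. Applying the maximum principle and letting $\varepsilon\to0$, we see that $\Psi$ is bounded above there. So $\Psi$ extends subharmonically to the compactification of $C$, and it is constant on $C$. Consequently $\Psi=0$ on $\mathcal T$.

Now take a closed holomorphic disc in $\mathcal T$. The mean of $\log e_y$ over its boundary, minus the value at its centre, is non-negative and has integral zero over $Y$. So it vanishes for almost every $y$. Apply this to a countable dense set of affine discs in the Bers embedding. By continuity, for almost every $y$, the function $\log e_y$ has the mean value property on all such discs, and hence is pluriharmonic. $\square$

## 4. Rigid classes

Suppose that, for some $J$, the global sections of $K\otimes\mathcal V$ span the fibre at some point. They then span on a dense open set, and (3.4) forces $\alpha=0$. Thus, in this situation, $H^1(\pi;\mathfrak g_\rho)$ contains no rigid class. We say that such a bundle is *generically generated*. The following lemma is essentially due to Landesman and Litt [21].

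**Lemma 4.1.** *If $\mathcal W$ is a unitary flat bundle whose irreducible summands have rank at most $g$, then $K\otimes\mathcal W$ is generically generated.*

*Proof.* We may assume that $\mathcal W$ is irreducible, hence stable of degree zero, and of rank $d\le g$. Let $\mathcal U$ be the subsheaf of $K\otimes\mathcal W$ generated by the global sections. By Riemann-Roch, $h^0(\mathcal U)\ge d(g-1)>0$. Suppose that $\mathcal U$ has rank $s<d$. Stability gives $\deg\mathcal U<s(2g-2)$.

The Harder-Narasimhan factors of $\mathcal U$ have slope at least $0$, since $\mathcal U$ is globally generated, and at most $2g-2$. A semistable bundle with slope in this range satisfies Clifford's inequality $h^0\le\frac12\deg+\operatorname{rank}$, see [3, Theorem 2.1]. Summing over the factors, we obtain
$$d(g-1)\le h^0(\mathcal U)\le\tfrac12\deg\mathcal U+s<sg\le(d-1)g.$$
Hence $d>g$, a contradiction. $\square$

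For groups of rank one we also use traces. View $F$ as the fundamental group of $\Sigma$ with a disc removed. The trace functions of simple closed curves generate the coordinate ring of the $\mathrm{SL}_2(\mathbf C)$-character variety of $F$, see [16]. At an irreducible representation this variety is smooth, and its tangent space is the first cohomology. Hence:

**(4.2)** *Let $\rho\colon F\to\mathrm{SU}(2)$ be irreducible, and let $u\in Z^1(F;\mathfrak{su}(2)_\rho)$. If $\operatorname{tr}(u(\gamma)\rho(\gamma))=0$ for every simple closed curve $\gamma$, then $u$ is a coboundary.*

**Proposition 4.3.** *If every simple factor of $\mathfrak g$ has dimension at most $\max(g,3)$, then there is no rigid class at any $\rho\in R$.*

*Proof.* Let $v$ be rigid. The decomposition of $\mathfrak g$ into simple ideals induces orthogonal decompositions of $\mathcal V$ and $v$. By (3.3), every component of $v$ satisfies (3.4) and has bounded energy on $\mathcal T$. By (4.1), the components in ideals of dimension at most $g$ vanish.

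Consider a component $[u]$ in an ideal $\mathfrak{su}(2)$. Lift the action on this ideal to a homomorphism $\tilde\rho\colon F\to\mathrm{SU}(2)$. If $\tilde\rho$ is reducible, the corresponding bundle is a sum of flat line bundles, and (4.1) applies again.

Suppose that $\tilde\rho$ is irreducible. Let $\gamma$ be a simple closed curve which is essential in $\Sigma$, and let $\xi\in\mathfrak{su}(2)$ be a unit vector fixed by $\tilde\rho(\gamma)$. Then $\xi$ extends to a parallel section over any annulus with core $\gamma$. For a representative $\eta$ of $[u]$, the closed real form $\langle\eta,\xi\rangle$ on the annulus has period $p=\langle u(\gamma),\xi\rangle$. If the annulus has modulus $\ell$, the energy of $\eta$ is at least $p^2\ell$. Since $\ell$ can be made arbitrarily large by the choice of $J$, we get $p=0$.

The traceless part of $\tilde\rho(\gamma)$ is fixed by $\tilde\rho(\gamma)$, so $\operatorname{tr}(u(\gamma)\tilde\rho(\gamma))=0$. The same holds for curves which are trivial in $\pi$, because $u$ vanishes on them. By (4.2), $[u]=0$. Thus $v=0$, which is absurd. $\square$

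**Proposition 4.4.** *Let $g\ge3$, and let $G$ be arbitrary. For $m$-almost every $[\rho]\in X$, there is no rigid class at $\rho$.*

*Proof.* Fix $J$ and a point $x\in\Sigma$. If $H^0(\mathcal V(x))=0$, Serre duality gives $H^1(K\otimes\mathcal V(-x))=0$, so the global sections of $K\otimes\mathcal V$ span the fibre at $x$. It therefore suffices to show that $H^0(\mathcal V(x))=0$ almost everywhere.

The Narasimhan-Seshadri-Ramanathan correspondence [26] identifies $X^\circ$ with a complex manifold of stable $G_{\mathbf C}$-bundles $E$ of one topological type, and $\mathcal V=\operatorname{ad}E$. The condition $H^0(\operatorname{ad}E(x))\ne0$ defines a closed analytic subset. The holomorphic structures of the given topological type form a complex affine space, in which the stable ones are open. So this subset is nowhere dense, and hence of measure zero, as soon as *one* bundle $E$ of the given type, stable or not, has $H^0(\operatorname{ad}E(x))=0$.

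Let $T\subset G_{\mathbf C}$ be a maximal torus, with Lie algebra $\mathfrak t$. Represent the topological type by a cocharacter $\lambda$ which is zero or minuscule, so that $|a(\lambda)|\le1$ for every root $a$. Choose the simple roots so that $a(\lambda)\le0$ for each of them. Let $E_0$ be induced from a general $T$-bundle of degree $\lambda$. Then
$$\operatorname{ad}E_0=(\mathfrak t\otimes\mathcal O)\oplus\bigoplus_aL_a .$$
Each $L_a(x)$ is a general line bundle of degree at most $2\le g-1$, so it has no sections. Thus $H^0(\operatorname{ad}E_0(x))=\mathfrak t$.

For a simple root $a$ we have $h^1(L_a(x))=g-2-a(\lambda)\ge1$, and $H^1(L_a)$ maps onto $H^1(L_a(x))$. Choose a $(0,1)$-form $\zeta_a$ with values in $L_a$ whose class in $H^1(L_a(x))$ is non-zero, and put $\zeta=\sum\zeta_a$. Since the simple roots span $\mathfrak t^*$, the map
$$\mathfrak t\to H^1(\operatorname{ad}E_0(x)),\qquad \tau\mapsto[\zeta,\tau]=-\sum a(\tau)\zeta_a,$$
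is injective.

Let $E_s$ be given by the operator $\bar\partial+s\zeta$. Suppose that $\operatorname{ad}E_s(x)$ had non-zero holomorphic sections for a sequence of non-zero $s\to0$. After normalization, a subsequence would converge, by ellipticity, to a non-zero $\tau\in\mathfrak t$, and $[\zeta,\tau]$ would be $\bar\partial$-exact. This contradicts injectivity. So $E_s$ has the required property for small $s\neq0$. $\square$

## 5. Spectral gap and strong ergodicity

**Theorem 5.1.** *Let $g\ge2$, and let $G$ be a compact connected semisimple Lie group whose simple factors have dimension at most $\max(g,3)$. Then $\Gamma$ acts with spectral gap on every component $X$ of $\operatorname{Hom}(\pi,G)/G$.*

*Proof.* Otherwise there are unit vectors $f_k$ of mean zero with $\|f_k\circ\varphi-f_k\|_2\to0$ for every $\varphi\in\Gamma$. Every weak limit point is invariant and has mean zero, so it vanishes by (1.3). Thus $(f_k)$ is a $\Gamma$-sequence. By (2.5) there is an invariant family, and by (3.6) there is a rigid class. This contradicts (4.3). $\square$

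**Corollary 5.2.** *Under these hypotheses, integration against $m$ is the only $\Gamma$-invariant mean on $L^\infty(X,m)$. Furthermore, let $p$ be a symmetric probability measure on $\Gamma$ whose support contains $1$ and generates $\Gamma$. Then there is $\theta<1$ such that*
$$\Big\|\sum_\varphi p^{*k}(\varphi)\,f\circ\varphi-\int f\,dm\Big\|_2\le\theta^k\|f\|_2$$
*for all $f\in L^2(X,m)$ and $k\ge1$.*

*Proof.* For an ergodic action of a countable group, uniqueness of the invariant mean is equivalent to a spectral gap [27], [29]. The averaging operator of $p$ is self-adjoint. On functions of mean zero, its spectrum stays away from $1$ by (5.1), and away from $-1$ because $p(1)>0$. $\square$

**Theorem 5.3.** *Let $g\ge3$, and let $G$ be any compact connected semisimple Lie group. Then $\Gamma$ acts strongly ergodically on every component $X$ of $\operatorname{Hom}(\pi,G)/G$.*

*Proof.* Otherwise there are almost invariant sets $B_k$ whose measures stay away from $0$ and $1$. After normalization, the functions $1_{B_k}-m(B_k)$ are uniformly bounded, and by (1.3) they form a $\Gamma$-sequence. By (2.5) and (3.6), rigid classes exist over a set of positive $m$-measure. This contradicts (4.4). $\square$

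## 6. Normal subgroups

In this section $G=\mathrm{SU}(2)$, so that $X$ and $X^\circ$ are connected. For an essential simple closed curve $\gamma$, let $T_\gamma$ be the Dehn twist, and put $\vartheta_\gamma=\arccos(\frac12\operatorname{tr}\rho(\gamma))$. This function is smooth on the open set $X_\gamma\subset X^\circ$ where the trace is not $\pm2$, and this set has full measure.

Let $\xi_\gamma$ be the Hamiltonian vector field of $\vartheta_\gamma$ with respect to $\omega$. By [14] and [16], its flow $\Phi^s$ on $X_\gamma$ is periodic, and $T_\gamma(x)=\Phi^{c\vartheta_\gamma(x)}(x)$ for a constant $c\ne0$. The trace functions of distinct simple closed curves are distinct functions on $X$, by [4].

**Theorem 6.1.** *For $G=\mathrm{SU}(2)$ and $g\ge2$, every infinite normal subgroup $N$ of $\Gamma$ acts ergodically and strongly ergodically on $X$.*

*Proof.* We first show that there is no uniformly bounded $N$-sequence. Suppose there is one. By (2.2), there is an $N$-invariant probability measure $\nu$ on $SX^\circ$ whose projection is at most $Cm$, for some constant $C$. We use a Riemannian metric on $X^\circ$ to represent rays by unit vectors.

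Fix $\gamma$. The group $N$ contains a pseudo-Anosov element [18], so there is $n\in N$ such that $\delta=n\gamma$ meets $\gamma$ essentially. Then $T_\gamma\delta\ne\delta$, so the trace function of $\delta$ is not $T_\gamma$-invariant. Its Poisson bracket with the trace function of $\gamma$ is therefore a non-zero analytic function on $X^\circ$. Hence $d\vartheta_\delta(\xi_\gamma)\ne0$ almost everywhere. Moreover, $T_\gamma^{-k}T_\delta^k=T_\gamma^{-k}nT_\gamma^kn^{-1}$ lies in $N$, whence
$$(T_\gamma^k)_*\nu=(T_\delta^k)_*\nu\quad\text{for all }k.\tag{6.2}$$
Call this measure $\nu_k$.

For $x\in X_\gamma$ and $w\in T_xX^\circ$,
$$DT_\gamma^k(w)=D\Phi^s\big(w+kc\,d\vartheta_\gamma(w)\,\xi_\gamma\big),\qquad s=kc\,\vartheta_\gamma(x).\tag{6.3}$$
The flow is periodic and preserves $\xi_\gamma$ and $\vartheta_\gamma$. So if $d\vartheta_\gamma(w)\ne0$, the direction of $DT_\gamma^k(w)$ is asymptotic to that of $\pm\xi_\gamma$ as $k\to\infty$. If $d\vartheta_\gamma(w)=0$, the vector stays in the kernel of $d\vartheta_\gamma$. In both cases, the value of $d\vartheta_\gamma$ on the normalized vector tends to zero. Applying this to $\delta$ in place of $\gamma$, we obtain
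$$\nu_k\{w:|d\vartheta_\delta(w)|>\varepsilon\}\to0\qquad\text{for every }\varepsilon>0.\tag{6.4}$$

Suppose that $q=\nu\{w:d\vartheta_\gamma(w)\ne0\}$ is positive. Choose a compact set $L\subset X_\gamma\cap X_\delta$ with $m(X\setminus L)\le q/2C$, on which $d\vartheta_\delta(\xi_\gamma)$ does not vanish. Choose $\varepsilon>0$ with $|d\vartheta_\delta(\xi_\gamma)|\ge2\varepsilon|\xi_\gamma|$ on $L$. Since $T_\gamma$ preserves $m$, the measure $\nu_k$ gives mass at most $q/2$ to the vectors based outside $L$. By (6.3), the lower limit of the left-hand side of (6.4) is then at least $q/2$. This is a contradiction.

Thus $\nu$-almost every $w$ is annihilated by $d\vartheta_\gamma$ for all $\gamma$. By (4.2), no non-zero tangent vector has this property. So there is no uniformly bounded $N$-sequence.

If the $\sigma$-algebra of $N$-invariant sets had no atoms, Rademacher functions for it would form such a sequence. Hence it has an atom. The group $\Gamma$ permutes the atoms and acts ergodically. So $X$ is, up to a null set, the union of finitely many atoms $B_1,\dots,B_l$ of equal measure. The set $\bigcup B_i\times B_i$ is $\Gamma$-invariant in $X\times X$ and has measure $1/l$. By (1.3) for the group $G\times G$, we have $l=1$. Thus $N$ is ergodic.

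Finally, a failure of strong ergodicity would now produce a uniformly bounded $N$-sequence, exactly as in the proof of (5.3). $\square$

## 7. Small genus

The hypothesis on dimensions in (5.1) enters only through (4.3). The argument gives a spectral gap on any component which carries no rigid class. However, (4.3) cannot hold for all $G$ and $g$. A non-zero class with finite orbit at a representation with finite image defines an invariant family, and is therefore rigid. Whether such classes exist is the subject of the conjecture of Putman and Wieland [25], and in genus 2 they do exist, by a theorem of Marković [23].

A rigid class need not produce almost invariant functions. A function which concentrates near a finite orbit must do so in all tangent directions, not merely in the rigid ones. We therefore expect a spectral gap for every $G$ when $g\ge3$, but we have not proved this. By the proofs of (2.2), (2.3), and (3.6), the mass of a sequence violating it would have to accumulate at representations which carry a rigid class, and by (4.4) these form a set of measure zero.
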